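\documentclass[twoside,10pt,a4paper,leqno]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}
\parskip=\medskipamount
\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Conj}[Thm]{Conjecture}
\newcommand{\itm}[1]{\makebox[2.3em][r]{\rm(#1)\ }}
\newcommand{\ok}{\hfill $\Box$}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}
\begin{center}{\large\bf Component groups of N\'eron models under wild ramification}\\[3mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{3mm}

The N\'eron model of an abelian variety over a discretely valued field can be recovered from a semistable model together with the action of a finite Galois group. Its most basic invariant is the finite group $\Phi$ of components of the special fibre. For a Jacobian, $\Phi$ is the torsion in the cokernel of the intersection matrix of a regular model of the curve. A tame action is linear in suitable coordinates \cite{S}, and then the passage between the two models is well understood \cite{E1}. In general, the part of $\Phi$ prime to the residue characteristic $p$ is determined by the $\ell$-adic Tate modules \cite{SGA7}. It was bounded by Lenstra and Oort \cite{LO} and by Lorenzini \cite{L2}, and Edixhoven \cite{E2} found exactly which groups occur as this prime-to-$p$ part.

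The $p$-part of $\Phi$ reflects the wild part of the action and has no such description. For Jacobians of toric rank $0$, Lorenzini \cite{L1} used regular models to show that the bound of Lenstra and Oort remains true with the prime $p$ included. For arbitrary abelian varieties there are results on the exponent of the $p$-part, due to McCallum and to Edixhoven, Liu and Lorenzini \cite{ELL}, and on the pieces which come from tori and lattices \cite{BX}. We know of no published bound for its order in terms of the dimension, even for potentially good reduction.

Our starting point is the paper \cite{KL} of Kir\'aly and L\"utkebohmert, who study wild automorphisms in order to pass from stable to regular models. We ask which component groups a wild descent can produce, and we answer this for all abelian varieties: Edixhoven's classification holds for the whole group $\Phi$, in every characteristic. The proof attaches to $\Phi$ a family of slightly ramified torsors over a large tame extension. The torsors which are trivial are controlled by the Lie algebra of the abelian variety. By Shafarevich duality, the others are controlled by the Lie algebra of its dual.

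{\small The exponents in Lemma~\ref{coord} are those of \cite{E1} in the tame case; for related work on them see \cite{HN}, \cite{EHN} and \cite{OV}. Our symbol $\beta$ is a variant of the pairings of Mazur and Tate \cite{MT}. We also borrow Cartier's $p$-typical curves and the coarsening argument of Ax and Kochen.}

Throughout, $R$ is a complete discrete valuation ring with field of fractions $K$, uniformizer $\pi$ and algebraically closed residue field $k$ of characteristic $p\ge0$. We normalize $v(\pi)=1$. Let $A$ be an abelian variety of dimension $g$ over $K$ with N\'eron model $\cA$, and put $\Phi=\cA_k/\cA_k^0$. The group $\cA_k^0$ is an extension of an abelian variety of dimension $a$ by the product of a torus of dimension $t$ and a unipotent group of dimension $u$. We call $(t,a,u)$ the {\it ranks} of $A$. The dual abelian variety $A'$, with N\'eron model $\cA'$, has the same ranks.

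\begin{Def}\em
Let $\ell$ be a prime. Let $\Lambda=\Z_\ell$, or $\Lambda=W(k)$ if $\ell=p$. For a module $M=\bigoplus_i\Lambda/\ell^{m_i}$ of finite length with $m_1\ge m_2\ge\ldots$, set
$$
\delta(M):=\sum_i(\ell^{m_i}-1)\;,\qquad
\omega_t(M):=\sum_{i>t}\big(\ell^{\lfloor m_i/2\rfloor}+\ell^{\lceil m_i/2\rceil}-2\big)\;,\qquad\omega:=\omega_0\;.
$$
\end{Def}

\begin{Thm}\label{main}
Let $t,a,u\ge0$ be integers, and let $\Phi$ be a finite abelian group with primary parts $\Phi_\ell$. For every $R$ as above, the following are equivalent:\\[2mm]
\itm{a} $\Phi$ is the component group of an abelian variety over $K$ with ranks $(t,a,u)$.\\[2mm]
\itm{b} $\sum_\ell\omega_t(\Phi_\ell)\le 2u$, where $\ell$ runs over all primes, including $\ell=p$.
\end{Thm}

N\'eron models commute with strict henselization and completion. Since $\ell^m-1\ge m(\ell-1)$ and $\ell\le2^{\ell-1}$, we obtain:

\begin{Cor}
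For an abelian variety over a discretely valued field with perfect residue field, the geometric component group $\Phi$ is generated by $t+2u$ elements. If $t=0$, for instance in the case of potentially good reduction, then
$$
\sum_{{\rm all}\ \ell}(\ell-1)\operatorname{ord}_\ell|\Phi|\le 2u\qquad\mbox{and}\qquad|\Phi|\le4^u\;.
$$
\end{Cor}

The first and main part of the proof is the implication (a)$\to$(b). We begin with elementary facts on $\delta$ and $\omega$. Say that $M$ has {\it type} $(n_1,n_2,\ldots)$ if it has a finite filtration $0=M_0\subset M_1\subset\ldots\subset M_r=M$ with $\ell M_j\subset M_{j-1}$ and $\operatorname{length}(M_j/M_{j-1})\le n_j$. Submodules and quotients inherit this property. We write $\varphi$ for Euler's function.

\begin{Lemma}\label{groups}
Let $0\to M'\to M\to M''\to0$ be exact.\\[1mm]
\itm{i} $\delta$ and $\omega$ do not increase when $M$ is replaced by $M'$ or $M''$. If $M''$ is generated by $t$ elements, then $\omega_t(M)\le\omega(M')$. The same holds with $M'$ and $M''$ interchanged.\\[1mm]
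\itm{ii} $\omega(M)\le\delta(M')+\delta(M'')$.\\[1mm]
\itm{iii} If $M$ has type $(n_j)$ and $\ell^hM=0$, then $\delta(M)\le\sum_jn_j\,\varphi(\ell^{\min(j,h)})$.
\end{Lemma}
{\it Proof.} (i) One has $m_i(M')\le m_i(M)$, and $m_i(M')\ge m_{i+t}(M)$ if $M''$ has $t$ generators. Duality interchanges $M'$ and $M''$.

Put $\lambda_b(M)=\operatorname{length}(\ell^bM)$. Define $c_b\ge0$ by $c_0+\ldots+c_{j-1}=\varphi(\ell^j)$ for $j\ge1$. Checking on cyclic modules gives
$$
\delta=\sum_{b\ge0}c_b\lambda_b\;,\qquad\omega=\sum_{b\ge0}c_b\lambda_{2b}\;.
$$
The submodule $\ell^bM\cap M'$ has colength $\lambda_b(M'')$ in $\ell^bM$. Multiplying by $\ell^b$ yields $\lambda_{2b}(M)\le\lambda_b(M')+\lambda_b(M'')$, which proves (ii). In (iii) we have $\lambda_b(M)\le\sum_{j>b}n_j$, since $\ell^bM_b=0$, and $\lambda_b(M)=0$ for $b\ge h$.\ok

For $d$ invertible in $k$ put $K(d)=K(s)$ with $s^d=\pi$. Let $R(d)$ be its ring of integers and $\cA(d)$ the N\'eron model of $A$ over $R(d)$. Let $u_\infty$ be the minimum of the unipotent ranks of the $\cA(d)$. We fix $d_0$ such that it is attained for all multiples $d$ of $d_0$. The next statement is due to Edixhoven \cite{E2}; we include a short proof.

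\begin{Prop}\label{tame}
$\sum_{\ell\ne p}\omega_t(\Phi_\ell)\le2(u-u_\infty)$.
\end{Prop}
{\it Proof.} Let $T\subset T_\ell A$ be the invariants of wild inertia, and let $\tau$ generate tame inertia. By \cite[IX, 2.4, 3.5, 3.6, 11.2]{SGA7}, the group $\Phi_\ell$ is isomorphic to the torsion of $T_\tau:=T/(\tau-1)T$, and $(\tau^d-1)^2=0$ for some $d$. Moreover, $\ker(\tau-1)$ has rank $2a+t$, and it meets the image of $\tau-1$ in rank $t$. So $T_0=\ker(\tau-1)^2$ has rank $2(g-u)$, and the torsion of $(T_0)_\tau$ has $t$ generators. Applying the rank formula over all $K(d)$, we see that $T$ has rank $2(g-u_\infty)$ and that the number of eigenvalues of a given order does not depend on $\ell$. Let $r_\ell$ be the number of eigenvalues $\ne1$ of $\ell$-power order. Then $\sum r_\ell\le2(u-u_\infty)$.

We may replace $T$ by the direct summand belonging to the eigenvalues of $\ell$-power order. Then $\bar T=T/T_0$ has rank $r_\ell$, and $0\to(T_0)_\tau\to T_\tau\to\bar T_\tau\to0$ is exact. Hence $\omega_t(\Phi_\ell)\le\omega(\bar T_\tau)$. Now $\bar T$ is an extension of two lattices $E$ on which $\tau$ has finite order and no invariants. Filtering $E$ by the kernels of $\tau^{\ell^j}-1$ shows that $E_\tau$ has a type $(n_j)$ with $\sum n_j\varphi(\ell^j)=\operatorname{rk}E$. Lemma~\ref{groups} gives $\omega(\bar T_\tau)\le r_\ell$.\ok

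From now on, until the end of the first part, let $p>0$. It remains to prove
$$
\omega_t(\Phi_p)\le2u_\infty\;.\leqno(*)
$$

\begin{Rem}\label{facts}\em
We will use three standard facts. Here $Y$ is a finite set of variables.

(i) If $R\to S$ is a regular homomorphism of noetherian rings, then $\cA(S)=A(S[1/\pi])$, because $S$ is a filtered limit of smooth $R$-algebras \cite{P}. This applies to $R[[Y]]$, to the $\pi$-adic completion $R\langle Y\rangle$ of $R[Y]$, and to their finite \'etale extensions.

(ii) Fix a finite Galois extension $L/K$ over which $A$ is semistable. Let $\cB$ be the identity component of the N\'eron model over $O_L$, with formal coordinates $z$ along the zero section. Let $\gamma\in A(K[[Y]])$ with $\gamma(0)=0$. If the series $z\circ\gamma$ have integral coefficients, then $\gamma\in\cA(R[[Y]])$, by Galois descent and (i). Likewise $\gamma\in\cA(R\langle Y\rangle)$ if the coefficients have positive valuation and tend to $0$. Since $\cB$ commutes with base change \cite[7.4/4]{BLR}, the coefficients are integral as soon as $\gamma$ is integral for the N\'eron model over some discretely valued extension of $K$.

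(iii) Let $D=R[Y]^\dagger$ be the ring of series in $R\langle Y\rangle$ which converge on a polydisc of radius $>1$. The pair $(D,\pi D)$ is henselian, as Newton's method converges on a slightly larger polydisc. Hence $\mathcal Z(D)\to\mathcal Z(k[Y])$ is surjective for every smooth quasi-projective $D$-scheme $\mathcal Z$. For affine $\mathcal Z$ see \cite{El}. In general, replace $\mathcal Z$ by an affine torsor under a vector bundle over $\mathcal Z$ (Jouanolou's trick).
\end{Rem}

We need a substitute for $K(d)$ whose ramification index is a power $q$ of $p$. Let $K_q=K(T)$ be the rational function field with the Gauss valuation $v(T)=1/q$. Its valuation ring is $R[T,\theta^{\pm1}]_{(T)}$, where $\theta=T^q/\pi$, and its residue field is $k(\theta)$. For $\lambda\in k^\times$ let $\rho_\lambda$ be the $K$-automorphism $T\mapsto[\lambda]T$; brackets denote Teichm\"uller representatives. It acts semilinearly on the N\'eron model over $K_q$.

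\begin{Lemma}\label{coord}
Let $(F,\varpi,e)$ be $(K(d),s,d)$ or $(K_q,T,q)$. Let $\cA_F$ be the N\'eron model over $F$, let $G$ be its special fibre, and let $G_0\subset G$ be the image of $\cA^0_k$ under base change.\\[1mm]
\itm{i} There are formal coordinates $x_1,\ldots,x_g$ of $A$ at $0$, defined over $K$, and integers $0\le e_\nu<e$ such that the $X_\nu=\varpi^{e_\nu}x_\nu$ are formal coordinates of $\cA_F$ along the zero section.\\[1mm]
\itm{ii} For any such system, the $x_\nu$ are formal coordinates of $\cA$. At most $u$ of the $e_\nu$ are non-zero, and $\Lie G_0$ is spanned by the $\partial/\partial X_\nu$ with $e_\nu=0$.\\[1mm]
\itm{iii} Let $F=K_q$. Then the kernel of $\cA(k)\to G(k(\theta))$ lies in $\cA^0(k)$. If $q$ is large, $G_0$ is semiabelian.
\end{Lemma}
{\it Proof.} (i) Let $\mathfrak n$ be the maximal ideal of $\mathcal O_{A,0}$. The ideal of the zero section of $\cA_F$ defines lattices $\Lambda_m\subset(\mathfrak n/\mathfrak n^{m+1})\otimes_KF$ with surjective transition maps. Call the elements $x\otimes\varpi^i$ homogeneous. It suffices to show that $\Lambda_1$ has a homogeneous basis and that homogeneous elements have homogeneous lifts. For $K(d)$, decompose into eigenspaces under the Galois group $\mu_d$.

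For $K_q$, let $\Lambda'_m$ be the intersection of $\Lambda_m$ with $(\mathfrak n/\mathfrak n^{m+1})\otimes K[T^{\pm1}]$. It is an $R[T,\theta^{\pm1}]$-module with localization $\Lambda_m$. It is stable under all $\rho_\lambda$, hence graded by the degree in $T$, by Vandermonde's determinant. All homogeneous elements of $R[T,\theta^{\pm1}]$ outside $(T)$ are units. So a graded module vanishes if its localization at $(T)$ does, and $\Lambda'_{m+1}\to\Lambda'_m$ is surjective. Multiplying by powers of $\theta$ puts the degrees in the required range.

(ii) The coefficients of $x_\nu$ in formal coordinates of $\cA$ lie in $K$ and have valuation $\ge-e_\nu/e>-1$. So they are integral. The inverse change of coordinates is integral by Remark~\ref{facts}(ii). The map of special fibres is therefore given by $X_\nu=x_\nu$ if $e_\nu=0$ and by $X_\nu=0$ otherwise. This determines $\Lie G_0$, and the number of non-zero $e_\nu$ is the dimension of the kernel. The kernel has no torsion of order prime to $p$, since such torsion lifts to $A(K)$ and injects into $G$. So its dimension is at most $u$.

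(iii) Let $P\in A(K)$ reduce to $0$ in $G$. The elements $b_\nu=T^{-e_\nu}X_\nu(P)$ of the completion of $K_q$ are fixed by all $\rho_\lambda$. The leading term of a fixed element has the form $c\pi^i$ with $c\in k$, so $b_\nu\in K$ by successive approximation. Let $\gamma$ be the formal curve $x_\nu=b_\nu Y$. Then $\gamma(Y/T)$ is integral for $\cA_F$. By Remark~\ref{facts}(ii), $\gamma\in\cA(R\langle Y\rangle)$. Its reduction is an affine line joining $0$ to the reduction of $P=\gamma(1)$.

Finally, the unipotent part of $\cA_k^0$ is an affine space, so it gives a point of $\cA(k[Y_1,\ldots,Y_u])$. Lift this point to $R[Y]^\dagger$. For large $q$ the lift is defined on the polydisc $v(Y_i)\ge-1/q$. By Remark~\ref{facts}(i) it is then a point of $\cA_F$ with values in restricted power series in the $TY_i$. So its reduction is independent of $Y$, and the unipotent part maps to $0$ in $G$.\ok

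\begin{Lemma}\label{gap}
There is $\eta>0$ such that, for all $d$, the exponents for $K(d)$ satisfy $e_\nu\le(1-\eta)d$.
\end{Lemma}
{\it Proof.} Let $\mathcal F$ be the scheme of Galois fixed points in the Weil restriction of $\cB$ to $R$. It is of finite type with generic fibre $A$. Choose $c$ with $\Lie A\cap\pi^c\Lie\cB\subset\Lie\cA$. By strong approximation \cite{PP}, there is $m\ge2$ such that every point of $\mathcal F(R[Y]/Y^m)$ through $0$ is congruent modulo $(\pi^c,Y^2)$ to a point of $\mathcal F(R[[Y]])\subset\cA(R[[Y]])$. Put $\eta=1/(m[L:K])$.

Suppose $e_\nu>(1-\eta)d$, and let $\gamma(Y)$ be the $x_\nu$-axis. As $\gamma(s^{-e_\nu}Y)$ is integral for $\cA(d)$, the coefficient of $Y^i$ in $z\circ\gamma$ has valuation $>i(1-\eta)$. It lies in $L^g$, so its valuation is $\ge i$ for $i<m$. Thus $\gamma(Y/\pi)$ defines a point of $\mathcal F(R[Y]/Y^m)$. Let $\gamma'$ approximate it as above. The tangent vector of $\gamma'-\gamma'(0)$ lies in $\Lie\cA$ and is congruent to $\pi^{-1}\partial/\partial x_\nu$ modulo $\pi^c\Lie\cB$. Hence $\pi^{-1}\partial/\partial x_\nu\in\Lie\cA$, contrary to Lemma~\ref{coord}(ii).\ok

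The Poincar\'e biextension extends uniquely to a biextension $\mathcal W$ of $(\cA,{\cA'}^0)$ by $\Gm$; cf.\ \cite[VIII, 7.1]{SGA7}. A point $P\in\cA(k)$ gives an extension $\mathcal W_P$ of ${\cA'_k}^0$ by $\Gm$. If $p^mP=0$, then $p^m\mathcal W_P$ is trivialized, so $\mathcal W_P$ comes from a well-defined extension by $\mu_{p^m}$. This gives a homomorphism
$$
\psi:\cA(k)[p^\infty]\longrightarrow\mathcal E:=\varinjlim_m\Ext({\cA'_k}^0,\mu_{p^m})\;.
$$
The transition maps are injective, because ${\cA'_k}^0$ is smooth and connected.

\begin{Lemma}\label{H}
There is a finite subgroup $H\subset\ker\psi$ such that the cokernel of $H\to\Phi_p$ is generated by $t$ elements.
\end{Lemma}
{\it Proof.} Let $B$ and $B'$ be the abelian quotients of $\cA_k^0$ and ${\cA'_k}^0$, and let $B''$ be the dual of $B'$. Restricting extensions to the linear part gives an exact sequence
$$
0\to B''(k)[p^\infty]\to\mathcal E\to(\mathbb Q_p/\Z_p)^t\;.
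$$
On the identity components, $\mathcal W_k$ comes from a homomorphism $B\to B''$, and this is an isogeny by the orthogonality theorem; cf.\ \cite[VIII, \S4 and IX, 2.4]{SGA7}. Semiabelian groups are divisible and unipotent groups are torsion. Therefore $\psi$ maps $\cA^0(k)[p^\infty]$ onto $B''(k)[p^\infty]$, and $\cA(k)[p^\infty]$ maps onto $\Phi_p$. So $\psi$ induces a map $\Phi_p\to(\mathbb Q_p/\Z_p)^t$ whose kernel is the image of $\ker\psi$. Let $H$ be generated by lifts of the elements of this kernel.\ok

We fix such an $H$, with a basis $P_i$ of orders $p^{h_i}$, and $h\ge1$ with $p^hH=0$. Let $V=\prod_iW_{h_i}$ be the product of the schemes of truncated Witt vectors. Then $V(k)=H\otimes W(k)$, and the isogeny $\operatorname{Frob}-1$ of $V_k$ has kernel $H$. For perfect fields $k'\supset k$ we have the perfect pairing
$$
V(k')\times V(k')\to W_h(k')\;,\qquad\langle c,b\rangle=\sum_ip^{h-h_i}c_ib_i\;.
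$$
Let $\cN$ be the set of positive integers $n<(g+1)p^h$ which are prime to $p$, and put $N=(g+1)p^{2h}$. In what follows, $d$ is a large multiple of $d_0$ of the form $p^f-1$. Note that $R(d)/\pi=k[s]/s^d$, also in mixed characteristic.

Let $Q$ be the Weil restriction of $\cA'(d)^0\otimes k[s]/s^N$ to $k$. For $n\in\cN$ we define a homomorphism $\beta=\beta_n:Q\to V_k$. Let $S$ be a $k$-algebra and $y\in Q(S)$. The biextension over $R(d)$ attaches to $y$ an extension of $\cA(d)$, hence of $\cA_k$, by $\Gm$ over $S[s]/s^N$. Locally on $\operatorname{Spec}S$, lift $P_i$ to this extension and multiply the lift by $p^{h_i}$. The result is a unit $\alpha_i(y)$ of $S[s]/s^N$, well defined up to $p^{h_i}$-th powers. The Artin--Hasse exponential gives a decomposition
$$
S[[s]]^\times\cong S^\times\times\prod_{p\nmid m}W(S)\;,
$$
in which a vector $b$ in the $m$-th factor corresponds to $E(b,s^m)=\prod_jE(b_js^{mp^j})$. Let $\beta(y)_i\in W_{h_i}(S)$ be the truncation of the $n$-th component of $\alpha_i(y)$.

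The Galois group $\mu_d$ acts on $Q$, and $\beta(\zeta y)=[\zeta^n]\beta(y)$. Since $H\subset\ker\psi$, the map $\beta$ vanishes on the image of ${\cA'_k}^0(k[s]/s^N)$.

If $J$ is a finite multiset of non-zero elements of $\Z[1/p]/\Z$, then {\it type $(J,n)$} means type $(n_j)$, where $n_j$ is the multiplicity of $n/p^j$ in $J$.

\begin{Prop}\label{positive}
For large $d$ there are a system of representatives $\cN_0\subset\cN$ of $(\Z/p^h)^\times$ and a multiset $J'$ with $|J'|\le u_\infty$ such that, for all $n\in\cN_0$, the image $I_n=\beta_n(Q(k))$ is a $W(k)$-submodule of $V(k)$ of type $(J',n)$.
\end{Prop}
{\it Proof.} Take coordinates $X_\nu=s^{e_\nu}x_\nu$ of $\cA'(d)$ as in Lemma~\ref{coord}. Multiplication by $p$ on $\Z/d$ rotates the $p$-adic digits, so for large $d$ the orbits $np^{\Z}\subset\Z/d$, $n\in\cN$, are distinct. Each unit class modulo $p^h$ has $g+1$ representatives in $\cN$. We can therefore choose $\cN_0$ such that no $-e_\nu$ lies in the orbit of an element of $\cN_0$.

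Let $\eta$ be given by Lemma~\ref{gap} for $A'$, and fix $r$ with $Np^{-r}<\eta/2$. For each $\nu$ such that $-e_\nu/d$ is within $N/d$ of a non-zero element of $p^{-r}\Z/\Z$, put that element into $J'$. For large $d$ it is unique, and $e_\nu$ is then not divisible by $d/d_0$. Lemma~\ref{coord}(ii), applied over $K(d_0)$, gives $|J'|\le u_\infty$.

Fix $n\in\cN_0$. The kernel $Q^+$ of $Q\to\cA'(d)_k$ is an affine space with coordinates $y_{\nu i}$, where $X_\nu=\sum_{0<i<N}y_{\nu i}s^i$. Under $\mu_d$, the coordinate $y_{\nu i}$ has weight $i-e_\nu$. Give it the degree $i$. The $(\nu,i)$-component of the group law has degree $\le i$, and it is $y_{\nu i}+y'_{\nu i}$ plus a polynomial in variables of degree $<i$. The components of $\beta$ have degree $<N$, because $\alpha_i$ can be represented by a power series in the $X_\nu$.

Let $\varepsilon\in\Z_p[\mu_d]$ be the idempotent of the orbit $np^{\Z}$, and put $C=\varepsilon Q^+$. Then $\beta\varepsilon=\beta$. On the graded pieces of the $s$-adic filtration, $\varepsilon$ is the projection to the coordinates with weight in $np^{\Z}$. By induction on this filtration, these coordinates identify $C$ with an affine space, and every other $y_{\nu i}$ is, on $C$, a polynomial of degree $\le i$ in them. So the group law of $C$ and $\beta|_C$ have degree $<N$.

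Suppose that $i-e_\nu\equiv np^j\bmod d$ with $-r<j\le f-r$. If $j\ge0$, then $0<np^j<\eta d$, and Lemma~\ref{gap} forces $i-e_\nu=np^j$. If $j<0$, then $i\le e_\nu$ for large $d$, and
$$
-e_\nu/d\equiv np^j+(np^j-i)/d\pmod\Z\;,
$$
so $\nu$ contributes $np^j$ to $J'$. In both cases we give $y_{\nu i}$ the rational weight $np^j$. Monomials of degree $<N$ then have weights in the finite set $p^{-r}\Z\cap[0,N^2]$, which injects into $\Z/d$ for large $d$. Thus the group law of $C$ and $\beta|_C$ are homogeneous for the rational weights. In other words, $\lambda\in k^\times$ acts on the group $C$ by $y_{\nu i}\mapsto\lambda^{p^j}y_{\nu i}$, and $\beta(\lambda y)=[\lambda]\beta(y)$.

Let $C_j\subset C(k)$ be the subgroup on which the coordinates of weight $<n/p^j$ vanish. Multiplication by $p$ has zero differential, so it is given by polynomials in the $p$-th powers of the coordinates. Hence $pC_j\subset C_{j-1}$. For $j\ge1$, the quotient $C_j/C_{j-1}$ is a $k$-vector space whose dimension is at most the multiplicity of $n/p^j$ in $J'$. By Lemma~\ref{coord}(ii), the subgroup of $Q^+$ defined by $y_{\nu i}=0$ for $i\le e_\nu$ comes from ${\cA'_k}^0(k[s]/s^N)$. Its $\varepsilon$-part is $C_0$, so $\beta(C_0)=0$. The groups $\beta(C_j)$ are stable under all $[\lambda]$, hence are $W(k)$-modules. So $\beta(Q^+(k))$ has type $(J',n)$.

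It remains to show $\beta(Q)=\beta(Q^+)$. Otherwise the connected unipotent group $\beta(Q)/\beta(Q^+)$ carries a non-zero additive eigenfunction with weight in $np^{\Z}$. Pull it back to $Q/Q^+=\cA'(d)^0_k$ and extract $p$-th roots until its differential is non-zero. Its weight is then some $-e_\nu$, contrary to the choice of $\cN_0$.\ok

Next we construct the torsors. Let $D=R[w]^\dagger$, where $w$ denotes the Witt coordinates of $V$. The $H$-covering $\operatorname{Frob}-1$ of $V_k$ lifts to a finite \'etale $H$-covering $D\to\tilde D$. The scheme of cocycles of $H$ with values in the Weil restriction of $\cA_{\tilde D}$ to $D$ is quasi-projective. It is smooth, being \'etale locally a power of $\cA$. By Remark~\ref{facts}(iii), the inclusion $H\subset\cA(k)$ lifts to a cocycle $\sigma\mapsto\xi_\sigma\in\cA(\tilde D)$. Let $\mathcal X_w$ be the corresponding $\cA$-torsor over $D$. By the same remark,
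$$
\mathcal X_{(w+w')+\pi w''}\cong\mathcal X_w+\mathcal X_{w'}\quad\mbox{over}\quad R[w,w',w'']^\dagger\;,
$$
where $w+w'$ is the Witt sum and $\pi w''$ is added coordinatewise. After inverting $\pi$, all these data are defined on polydiscs of some radius $>1$, which does not depend on $d$.

For large $d$ we can therefore evaluate at $w=[s^{-n}]c$, where $n\in\cN$, $c\in V(S)$ and $S$ is any $\pi$-adically complete flat $R(d)$-algebra. By the isomorphism above we obtain a homomorphism, functorial in $S$,
$$
\xi:V(S/\pi S)\longrightarrow H^1(S[1/\pi],A)\;,\qquad c\longmapsto\mathcal X_{[s^{-n}]c}\;.
$$
For a field $F\supset K$, a point $y\in A'(F)$ is an extension of $A_F$ by $\Gm$. Its boundary map defines Tate's pairing $H^1(F,A)\times A'(F)\to\Br(F)$. For a perfect field $k'\supset k$ put $R_{k'}=R\,\widehat\otimes_{W(k)}W(k')$, and similarly for $R(d)$.

\begin{Lemma}\label{pairing}
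The following holds for large $d$. Let $k'\supset k$ be perfect, $S=R(d)_{k'}$, $c\in V(k')\subset V(S/\pi S)$ and $y\in\cA'(d)^0(S)$. If $\langle c,\beta(y)\rangle=0$, then Tate's pairing of $\xi(c)$ and $y$ is zero.
\end{Lemma}
{\it Proof.} Otherwise there are, for some $n$, counterexamples $(d_m,k_m,S_m,c_m,y_m)$ with $d_m\to\infty$. Take ultraproducts $k^*$, $S^*$, $c^*$ along a non-principal ultrafilter. Then $O=S^*[1/s]$ is a henselian valuation ring with maximal ideal $\mathfrak p=\bigcap_js^jS^*$. We have $\pi\in\mathfrak p$ and $S^*/\mathfrak p=k^*[[s]]$, so the residue field of $O$ is $\kappa=k^*((s))$.

Every element of $D$ has the form $f_0+\pi f_1$ with $f_0\in R[w]$ and with $v(f_1)\ge-1/2$ on a polydisc of radius $>1$. So evaluation at lifts of the $[s^{-n}]c_m$ defines a homomorphism $D\to O$, which induces $w\mapsto[s^{-n}]c^*$ on $k[w]\to\kappa$. Put $\tilde O=\tilde D\otimes_DO$. Its reduction $\tilde\kappa$ is the Artin--Schreier--Witt algebra of $[s^{-n}]c^*$, and $\xi_\sigma\in\cA(\tilde O)$ reduces to the constant point $\sigma$.

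Let $\tilde S_m$ be the ring of integers of the specialization of $\tilde D$ over $S_m[1/\pi]$. Then $\tilde O=\tilde S^*[1/s]$, as both are the integral closure of $O$. So, for almost all $m$, the specialization of $\xi_\sigma$ lies in $\cA(\tilde S_m)$ and is congruent to $\sigma$ modulo $s^{j_m}$, where $j_m\le d_m$ tends to infinity along the ultrafilter.

The point $y_m$ defines an extension $\mathcal E_m$ of $\cA_{S_m}$ by $\Gm$. Lift each $\sigma\in H$ to $\mathcal E_m(S_m/\pi)$. Then lift $\xi_\sigma$ to $\mathcal E_m(\tilde S_m)$ so that the two lifts agree modulo $s^{j_m}$. The coboundaries of the latter lifts represent Tate's pairing, and they define a class in $H^2(H,\tilde O^\times)\subset\Br(O)$. The reduction of this class is computed from the former lifts. Up to sign, it is the sum of the cyclic algebras
$$
\sum_i\big[\,[s^{-n}]c_i^*\,,\,\alpha_i\,\big)\in\Br(\kappa)\;,
$$
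where $\alpha_i\in k^*[[s]]^\times$ reduces modulo $s^N$ to the ultraproduct of the $\alpha_i(y_m)$.

By Witt \cite{W}, the $p^h$-torsion of $\Br(\kappa)$ is $W_h(k^*)/(\operatorname{Frob}-1)$, and the class of $[x,\alpha)$ is given by the residue vector, whose ghost components are $\operatorname{Res}(x^{(j)}\,d\log\alpha)$. As $d\log E(b,s^m)=m\sum_jb^{(j)}s^{mp^j}\,d\log s$, the residue vector of $[s^{-n}]c$ and $E(b,s^m)$ is $ncb$ for $m=n$ and is $0$ otherwise. So our sum has the invariant $n\langle c^*,\beta(y^*)\rangle=0$. Since $O$ is henselian, $\Br(O)\to\Br(\kappa)$ is injective. Hence our $2$-cocycle is a coboundary. The same is then true for almost all $m$, a contradiction.\ok

We now fix $d$ so large that Proposition~\ref{positive} and Lemma~\ref{pairing} hold. For $n\in\cN_0$ let $Z_n\subset V(k)$ be the orthogonal complement of $I_n$.

Shafarevich duality was proved for the $p$-part by B\'egueri \cite{Be}, Bester \cite{Bs} and Bertapelle \cite{Bt}; see Suzuki \cite{Su} for the formulation by cup products. It identifies $H^1(K,A)$ with the group of extensions of the proalgebraic group ${\cA'}^0(R)$ by $\mathbb Q/\Z$. The fibre of the extension over a point $y\in{\cA'}^0(R_{k'})$ is the residue in $H^1(k',\mathbb Q/\Z)$ of Tate's pairing with $y$. Taking for $y$ the generic point, we get the form which we use.
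\begin{quote}\it
A class in $H^1(K,A)$ vanishes if it pairs to zero with ${\cA'}^0(R_{k'})$ for every perfect field $k'\supset k$.
\end{quote}

\begin{Prop}\label{disc}
Let $q$ be a large power of $p$. Then for all $n\in\cN_0$ and $c\in Z_n$, the class $\xi(c\,[y^q])$ vanishes over $R(d)[[y]][1/\pi]$, where $y$ is a variable.
\end{Prop}
{\it Proof.} The assertion is preserved by sums and by the substitutions $y\mapsto[\lambda]y$ and $y\mapsto y^p$. As $Z_n$ is finitely generated, it suffices to find $q$ for one $c$.

Let ${\bf y}=(y_0,\ldots,y_{h-1})$ be a Witt vector of variables, and put $S_q=R(d)\langle y_0^{1/q},\ldots,y_{h-1}^{1/q}\rangle$. Let $X$ be the torsor $\xi(c\,{\bf y})$ over $S_1[1/\pi]$. Let $O$ be the strict henselization of the discrete valuation ring $\bigcup_q(S_q)_{(s)}$. Its residue field $k_1$ is algebraically closed, and its completion is $R(d)_{k_1}$, in which the $y_j$ are Teichm\"uller representatives. The identity $\langle c,\beta(\cdot)\rangle=0$ holds on $Q(k)$, hence on $Q(k')$ for all perfect $k'\supset k$. So Lemma~\ref{pairing} and duality over $R(d)_{k_1}$ show that $X$ has a point over the completion of $O[1/\pi]$.

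As $X$ is smooth and $O$ is henselian, $X$ has a point over $O[1/\pi]$. It therefore has a point over $S'[1/\pi]$ for some $q$ and some \'etale $S_q$-algebra $S'$ with $S'/sS'\ne0$. Choose a $k$-point of $S'$. Let ${\bf z}\in W_h(k)$ be the value of $(y_j^{1/q})_j$ there, and let $\tilde{\bf z}\in W_h(R)$ be a lift. The map $S_q\to R(d)[[y]]$ which sends $(y_j^{1/q})_j$ to the Witt sum $\tilde{\bf z}+[y]$ extends to $S'$. Modulo $\pi$ it sends ${\bf y}$ to ${\bf z}^{(q)}+[y^q]$, where ${\bf z}^{(q)}=(z_j^q)_j$. Hence
$$
\xi(c\,{\bf z}^{(q)})+\xi(c\,[y^q])=0\;.
$$
Setting $y=0$ shows that the first term vanishes.\ok

We apply Lemma~\ref{coord} with $K(d)$ as the ground field, so that now $\theta=T^q/s$. Fix $q$ so large that Proposition~\ref{disc} holds and $G_0$ is semiabelian. Here $G$ is the special fibre of the N\'eron model over $K(d)_q$; it is a group over $\kappa=k(\theta)$. Let $\bar H\subset G(\kappa)$ be the image of $H$. Let $J$ be the multiset of the non-zero classes $-e_\nu/q$. Then $|J|\le u_\infty$.

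\begin{Prop}\label{negative}
For $n\in\cN_0$, the image $\bar Z_n$ of $Z_n$ in $\bar H\otimes W(k)$ has type $(J,n)$.
\end{Prop}
{\it Proof.} Extend $\rho_\lambda$ to $\kappa[Y]$ by $Y\mapsto\lambda^{-n}Y$. Let $C$ be the group of morphisms $\phi:\mathbb A^1_\kappa\to G/\bar H$ with the following properties:\\[1mm]
\itm{1} $\phi(0)=0$, and $\phi$ commutes with all $\rho_\lambda$.\\[1mm]
\itm{2} The pull-back of the $\bar H$-covering $G\to G/\bar H$ is the Artin--Schreier--Witt covering of $c(\phi)[\theta^nY^q]$, for some $c(\phi)\in\bar H\otimes W(k)$.\\[1mm]
\itm{3} $\sum_{\zeta^\ell=1}\phi(\zeta Y)=0$ for all primes $\ell\ne p$.\\[1mm]
The element $c(\phi)$ is unique, because a non-constant monomial is not of the form $b^p-b$. So $\phi\mapsto c(\phi)$ is additive. For $\mu\in k^\times$, the substitution $Y\mapsto\mu Y$ preserves each of the conditions and multiplies $c(\phi)$ by $[\mu^q]$.

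We first show that $\bar Z_n\subset c(C)$. Let $c\in Z_n$. Let $S$ be the ring of restricted power series in $Y$ over the completed valuation ring of $K(d)_q$. Substitute $y=T^nY$ in Proposition~\ref{disc}. Then $s^{-n}y^q=\theta^nY^q$ is integral, so the torsor in question comes from a homomorphism $D\to S$. Put $\tilde S=\tilde D\otimes_DS$. The trivialization is a point $P\in A(\tilde S[1/\pi])$ with $\sigma P-P=\xi_\sigma$. It is invariant under the $\rho_\lambda$, since these fix $R(d)[[y]]$. The covering has an invariant section over $Y=0$, and we subtract from $P$ its value at this section. By Remark~\ref{facts}(i), $P$ reduces to a point of $G(\tilde S/T\tilde S)$. This point descends to a morphism $\phi$ with (1) and (2), and $c(\phi)$ is, up to sign, the image of $c$.

Over $\bar\kappa$, the morphism $\phi$ takes values in the unipotent part of $G/\bar H$, which embeds into a product of truncated Witt groups. So $\phi$ is killed by a power of $p$. Its Witt components are finite sums of shifted Teichm\"uller lifts of monomials, so (3) holds for almost all $\ell$. For each remaining $\ell$, replace $\phi$ by $\phi-\frac1\ell\sum_\zeta\phi(\zeta Y)$. These commuting projections do not change $c(\phi)$, as $\sum_\zeta[\zeta^q]=0$. This proves $\bar Z_n\subset c(C)$.

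Now let $\phi\in C$, and let $\phi'$ be its image in $G/(\bar H+G_0)$. If $\phi'=0$, then $\phi$ maps the affine line to a semiabelian variety, so $\phi=0$. Otherwise let $m$ be the order of vanishing of $\phi'$ at $Y=0$. By (3), $m$ is a power of $p$. By Lemma~\ref{coord}(ii), the leading coefficient is a vector $(\gamma_\nu)$ over $\kappa$, indexed by the $\nu$ with $e_\nu\ne0$. Condition (1) says
$$
\lambda^{-nm}\gamma_\nu(\lambda^q\theta)=\lambda^{e_\nu}\gamma_\nu(\theta)\quad\mbox{for all }\lambda\in k^\times\;.
$$
So $\gamma_\nu=0$ unless $q$ divides $e_\nu+nm$, and in that case $\gamma_\nu\in k\cdot\theta^{(e_\nu+nm)/q}$. In particular $m<q$.

Let $C_j$ consist of those $\phi$ for which $\phi'$ vanishes to order $\ge q/p^j$. Then $C_0=0$ and $pC_j\subset C_{j-1}$. The leading coefficient identifies $C_j/C_{j-1}$ with a $k$-vector space whose dimension is at most the multiplicity of $n/p^j$ in $J$. The substitution $Y\mapsto\mu Y$ acts on it by $\mu^{q/p^j}$. Hence the $W(k)$-modules $c(C_j)$ show that $c(C)$, and with it $\bar Z_n$, has type $(J,n)$.\ok

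{\it Proof of the first part of Theorem}~\ref{main}.\\[2mm]
(a)$\to$(b): By Proposition~\ref{tame} it suffices to prove $(*)$. The cokernel of $\bar Z_n\to\bar H\otimes W(k)$ is a quotient of $V(k)/Z_n$, which is dual to $I_n$. So Lemma~\ref{groups} gives
$$
\omega(\bar H)\le\delta(\bar Z_n)+\delta(I_n)\quad\mbox{for all }n\in\cN_0\;.
$$
Estimate the right side by Lemma~\ref{groups}(iii) and Propositions~\ref{positive} and~\ref{negative}, and average over the $\varphi(p^h)$ elements $n\in\cN_0$. An element of $J$ or $J'$ of order $p^j$ equals $n/p^j$ for at most $\varphi(p^h)/\varphi(p^{\min(j,h)})$ of them. So it contributes at most $1$ to the average, and
$$
\omega(\bar H)\le|J|+|J'|\le2u_\infty\;.
$$
The trace map shows that $d$ kills the kernel of the map from $\Phi$ to the component group of $\cA(d)$. So this map is injective on $\Phi_p$. By Lemma~\ref{coord}(iii), $H\to\Phi_p$ therefore factors through $\bar H$. Lemmas~\ref{H} and~\ref{groups}(i) now yield $\omega_t(\Phi_p)\le\omega(\bar H)\le 2u_\infty$.\ok

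For the converse we need examples which work in every residue characteristic $p\ge0$.

\begin{Lemma}\label{example}
Let $\ell^m>2$ be a prime power. There is a Jacobian over $K$ with component group $\Z/\ell^m$ and ranks $(0,0,\frac12\omega(\Z/\ell^m))$.
\end{Lemma}
{\it Proof.} Write $q=\ell^{\lfloor m/2\rfloor}$ and $qr=\ell^{\lceil m/2\rceil}$. Put $b=1$ if $m>1$ and $b=2$ if $m=1$. Consider the curve
$$
1+\pi x^q+x^by^r+\pi y^{-1}=0
$$
in the toric surface of its Newton polygon. This polygon is a quadrilateral whose edge vectors are primitive and generate $\Z^2$. So the curve has four smooth rational points at infinity. Let $(n_i)$ be the primitive affine relation between the four exponents. At a singular point in the torus, the four terms would be proportional to $(n_i)$. Then a non-zero power of $\pi$ would equal $\prod n_i^{n_i}$, which we exclude by the choice of $\pi$. So the curve is smooth, and its genus is $(qr+q-2)/2$ by Pick's formula.

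The valuations of the coefficients divide the polygon along the segment from $(0,0)$ to $(q,0)$. On the two triangles they are given by $(i,j)\mapsto i/q-bj/(qr)$ and $(i,j)\mapsto i/q-j$. The denominators $qr$ and $q$ equal the normalized areas. So both reduced face equations have the form $1+X+Y=0$, and the curve is $\Delta_v$-regular in the sense of Dokchitser. By \cite[Theorem 3.14]{D} it has a regular model whose special fibre is a tree of rational curves. Two of them, of multiplicities $qr$ and $q$, are joined by a chain. Each of the two carries two further chains, which end in a component of multiplicity $1$ meeting a point at infinity. (For $q=1$ the chains on the second curve may be empty.) Hence $t=a=0$. The order of $\Phi$ is $\prod N_i^{d_i-2}=q^2r=\ell^m$, where $N_i$ are the multiplicities and $d_i$ the valences; cf.\ \cite[9.6/6]{BLR}.

The cokernel of the intersection matrix of a tree is generated by the leaves. So the group $\Z^3$ of divisors of degree $0$ at infinity maps onto $\Phi$. The divisors of $x$ and $y$ map to zero. They span a direct summand of rank $2$, because the edge vectors generate $\Z^2$. Thus $\Phi$ is cyclic.\ok

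{\it Proof of the second part of Theorem}~\ref{main}.\\[2mm]
(b)$\to$(a): Ranks and component groups are compatible with products. A product of $t$ Tate curves realizes the first $t$ cyclic factors of all $\Phi_\ell$. Lemma~\ref{example} realizes the remaining factors of order $>2$. The remaining factors $\Z/2$ are realized in pairs by elliptic curves of type ${\rm I}_0^*$, and a last single one by a curve of type III. So far the unipotent rank is $\lceil\frac12\sum\omega_t(\Phi_\ell)\rceil\le u$. Complete the product by elliptic curves of type II and by $a$ elliptic curves with good reduction.\ok

As $d$ becomes more and more divisible, the ordered numbers $e_\nu/d$ converge to Edixhoven's jumps of $A$. Propositions~\ref{positive} and~\ref{negative} bound $\Phi_p$ in terms of exponents of this kind, and they suggest an exact formula.

\begin{Conj}\em
Let $t=a=0$. Let $\zeta_\nu$ and $\zeta'_\nu$ be the images of the jumps of $A$ and $A'$ under the standard isomorphism of $\mathbb R/\Z$ with the complex unit circle. Then
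$$
|\Phi|=\prod_{\nu=1}^g|1-\zeta_\nu|\cdot|1-\zeta'_\nu|\;.
$$
\end{Conj}
For elliptic curves this can be read off from the Kodaira types. We have not proved it in general.

\end{document}
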